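\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\g}{\mathfrak g}
\newcommand{\gt}{\tilde{\mathfrak g}}
\newcommand{\h}{\mathfrak h}
\newcommand{\f}{\mathfrak f}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathbb O}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
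\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\GF}{\mathcal C_{(\g,\f)}}
\newcommand{\Aff}{\mathcal{AFF}}
\newcommand{\fu}{\mathbin{\dot\otimes}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\Umod}{U_\chi\text{-}\mathrm{mod}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\mult}{mult}

\begin{document}
\title[Affine $(\g,\f)$ modules and cyclic representations]
{A Kazhdan--Lusztig equivalence between affine $(\g,\f)$ modules and
cyclic representations of quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Kazhdan--Lusztig category of an affine Kac--Moody algebra acts on the
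affinization of the category of admissible $(\g,\f)$ modules, for any
subalgebra $\f$ reductive in a simple Lie algebra $\g$. Yakimov asked whether
this action leads to functors to representations of the quantum group. We
construct such functors for every $\f$, at levels corresponding to roots of
unity of odd order. To each irreducible module $V$ we attach a conjugacy class
in the adjoint group. We prove that the category generated by $V$ under fusion,
taken modulo the modules with smaller classes, is equivalent to a category of
equivariant modules over the De Concini--Kac quantum group with the
corresponding central character. The equivalence carries fusion to the ordinary
tensor product. The Kazhdan--Lusztig category is the case of the unit class, and
every irreducible representation of the De Concini--Kac algebra is obtained
from an affine highest weight module.
\end{abstract}
\maketitle

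\section{Introduction}

Fix a complex simple Lie algebra $\g$, with adjoint group $G$, Cartan
subalgebra $\h$, root lattice $Q$, weight lattice $\Lambda$ and lacing number
$d$. Long roots have square length $2$. We consider modules of central charge
$\kappa-h^\vee$ over the untwisted affine algebra $\gt$, where $\kappa$ is a
negative rational number.

Let $\f$ be a subalgebra reductive in $\g$, and let $\GF$ be the category of
admissible $(\g,\f)$ modules of finite length. Its affinization
\[
\cM=\Aff(\GF)_\kappa
\]
was introduced in \cite{Y}. It consists of the finitely generated smooth
$\gt$ modules which are sums of generalized eigenspaces of the Sugawara
operator $L_0$, with eigenvalues bounded below and eigenspaces in $\GF$. These
modules have finite length. The irreducible ones are the tops $\Irr(M)$ of the
modules $\Ind(M)$ induced from irreducible $M\in\GF$. For $\f=\g$ one gets the
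category $\cO_\kappa$ of Kazhdan and Lusztig. By the main theorem of \cite{Y},
$\cO_\kappa$ acts on $\cM$ through the fusion product $\fu$.

We assume throughout that
\[
\zeta=\exp(\pi i/d\kappa)
\]
has odd order $\ell$, larger than the Coxeter number and prime to $d$ and to
$|\Lambda/Q|$. We also assume that $\kappa$ is in the range of the
Kazhdan--Lusztig equivalence \cite{KL,Lu}. For instance one can take
$\kappa=-\ell/2d$ with $\ell$ as above and large. The equivalence identifies
the modules in $\cO_\kappa$ with weights in $Q$ with the finite dimensional
modules over Lusztig's quantum group with weights in $Q$. We call this braided
category $\cB$. Conventions are chosen so that its double braiding is
$R_{21}R$. The Frobenius pullback to $\cB$ of a $G$ module $E$ is written
$E^{[1]}$.

The question was raised in \cite{Y} whether the action of $\cO_\kappa$ gives
functors from $\cM$ to representations of the quantum group. For general $\f$
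there is no quantum subgroup to play the role of $\f$, so it is not clear what
the target should be. We show that the cyclic representations provide one.

Let $U_\zeta$ be the De Concini--Kac algebra, with generators
$E_i,F_i,K_i^{\pm1}$. For a character $\chi$ of its $\ell$-center, let $U_\chi$
be the corresponding quotient, of dimension $\ell^{\dim\g}$. The category
$\cB$ acts on the category $\Umod$ of finite dimensional modules by the tensor
product. There is an element $g(\chi)\in G$ such that $R_{21}R$ acts on
$E^{[1]}\otimes N$ as $g(\chi)\otimes1$ for all $E$ and all $N\in\Umod$. These
elements fill the big Bruhat cell \cite{DKP,GJS}, so they meet every conjugacy
class.

\begin{definition}
An \emph{action} of an algebraic group $H$ on $\Umod$ consists of a projective
generator $\Pi$ and a rational action of $H$ on the algebra $\End(\Pi)$. An
\emph{equivariant module} is a module $N$ together with a rational action of
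$H$ on $\Hom(\Pi,N)$, compatible with the action of $\End(\Pi)$. Equivariant
modules form a category $\Umod^H$.
\end{definition}

On the affine side put $\theta=\exp(2\pi iL_0)$, and consider the monodromy
\begin{equation}\label{mon}
m_{X,V}=\theta_{X\fu V}\circ(\theta_X^{-1}\fu\theta_V^{-1}),
\qquad X\in\cB,\ V\in\cM.
\end{equation}
The matrix coefficients of the operators $m_{E^{[1]},V}$ define an action of
$\CC[G]$ on $V$. When $V$ is irreducible, its annihilator is the ideal of the
closure of one conjugacy class $C(V)\subset G$, see Lemma \ref{class}.

\begin{definition}
For an irreducible $V\in\cM$, let $\gen V$ be the full subcategory of all
subquotients of the modules $X\fu V$, $X\in\cB$. A module in $\gen V$ is
\emph{small} if $C(W)\ne C(V)$ for each of its composition factors $W$. The
Serre quotient of $\gen V$ by the small modules is denoted by $\cK(V)$.
\end{definition}

The following is our main result.

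\begin{theorem}\label{main}
Let $\f$ be any subalgebra reductive in $\g$, let $V\in\Aff(\GF)_\kappa$ be
irreducible, and let $\chi$ be such that $g(\chi)\in C(V)$. Then there exist a
subgroup $H$ of finite index in the centralizer of $g(\chi)$, an action of $H$
on $\Umod$, and an equivalence of $\cB$ module categories
\[
\cK(V)\;\cong\;\Umod^H .
\]
The resulting functor $F\colon\gen V\to\Umod$ is exact and satisfies
\[
F(X\fu W)\cong X\otimes F(W),\qquad X\in\cB,\ W\in\gen V.
\]
It kills exactly the small modules, and it takes irreducible modules to
completely reducible ones.
\end{theorem}

The second theorem describes the classes which appear. For $\g$ modules $M$ and
$M'$, let $\cL(M,M')$ be the largest subspace of $\Hom_\CC(M,M')$ on which the
adjoint action of $\g$ integrates to $G$. For $\lambda\in\h^*\cong\h$ put
\[
s_\lambda=\exp(2\pi i\ell\lambda/\kappa)\in G .
\]
This element depends only on $\lambda$ modulo $\Lambda$.

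\begin{theorem}\label{second}
Let $M\in\GF$ be irreducible, with infinitesimal character $\lambda$, and let
$V=\Irr(M)$.

\textup{(1)} The semisimple part of an element of $C(V)$ is conjugate to
$s_\lambda$.

\textup{(2)} Assume that $\lambda\in\Lambda$ and that $\Ind(M)$ is irreducible.
Let $\OO$ be the dense nilpotent orbit in the associated variety of $\Ann M$.
Then $C(V)=\exp\OO$ and
\[
[Z_G(g(\chi)):H]\,\big(\dim F(V)\big)^2=\ell^{\dim\OO}\,\mult_\OO\cL(M,M).
\]

\textup{(3)} Every conjugacy class of $G$ is the class of an irreducible
highest weight $\gt$ module. Every irreducible $U_\zeta$ module is a direct
summand of the image of an irreducible highest weight module under one of the
functors $F$.
\end{theorem}

\begin{example}
(1) If $V$ is the vacuum module, then $C(V)=\{1\}$, $\cK(V)=\cB$ and $H=G$. For
trivial $\chi$, Theorem \ref{main} reduces to the Kazhdan--Lusztig equivalence
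combined with the description \cite{AG} of $\cB$ by equivariant modules over
the small quantum group.

(2) If $V$ is an irreducible Verma module, then $C(V)$ is a regular class, see
Proposition \ref{regular}.

(3) Let $M$ be any irreducible admissible $(\g,\f)$ module with the
infinitesimal character of the trivial representation, for instance a
Harish-Chandra module of a real form of $G$. Then $\Ind(M)$ is irreducible, see
Remark \ref{alcove}. So $M$ is quantized by the finite dimensional module
$F(\Ind M)$, whose $\ell$-character records the associated variety of $\Ann M$.
\end{example}

The Kazhdan--Lusztig equivalence has been extended before for highest weight
modules. Chen and Fu \cite{CF}, following a conjecture of Gaitsgory \cite{G},
related the integral affine category $\cO$ to the mixed quantum group. Their
equivalence is one of derived categories, and it is not exact at rational
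levels. Losev \cite{Lo} and Vu \cite{Vu} related quantum category $\cO$ and
quantum Harish-Chandra bimodules at odd roots of unity to the affine Hecke
category.

Closest to Theorem \ref{main} is the work of Bezrukavnikov \cite{B1,B3} and
Bezrukavnikov--Losev \cite{BL}. It describes cell subquotients of the affine
Hecke category by centralizers of unipotent elements and connects them with
modular representations. The idea of reading a conjugacy class from the
monodromy of a central functor comes from \cite{B1}. These results are geometric
and do not involve the fusion product. Theorem \ref{main} is an equivalence of
abelian categories compatible with fusion. It covers all $\f$ and all
infinitesimal characters, including singular and nonintegral ones.

In Section 3 we reduce Theorem \ref{main} to two finiteness properties, using
the quantum moment maps of Ben-Zvi, Brochier and Jordan \cite{BBJ}. These
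properties are the main part of the proof. In Section 4 we derive them for
highest weight modules from a lower bound on the Jordan blocks of $L_0$. In
Section 5 we transfer them to arbitrary $\f$ through Harish-Chandra bimodules,
in the manner of \cite{BG,MS}. Theorem \ref{second} is proved in Section 6.

We do not describe how the categories $\cK(V)$ are glued inside $\cM$, and we do
not treat roots of unity of even order. Both problems seem worth pursuing.

\section{Properties of the fusion action}

From now on $X$ denotes an object of $\cB$ and $E$ a finite dimensional $G$
module. Let $M\mapsto M^d$ and $V\mapsto D(V)$ be the dualities of $\GF$ and
$\cM$ from \cite[Section 4]{Y}, and put $\Coind(M)=D(\Ind(M^d))$. For
irreducible $M$, the image of the canonical map $\Ind(M)\to\Coind(M)$ is
$\Irr(M)$.

We take the following from the construction in \cite{KL}, as extended to $\cM$
in \cite[Theorem 1.6, the discussion after it, and Section 5]{Y}. See also
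\cite[Section 7 and Appendix]{VV}.

\smallskip
(F1) $\Hom(X\fu V,W)$ is the space of linear forms on $X\otimes V\otimes D(W)$
which are invariant under the regular $\g$ valued functions on
$\mathbb P^1\setminus\{1,0,\infty\}$. The three modules are placed at $1$, $0$
and $\infty$.

\smallskip
(F2) $\cM$ is a braided module category over $\cB$, with braiding \eqref{mon}.
Its constraints are defined by the Knizhnik--Zamolodchikov connection. Namely,
a morphism $f\colon(X_1\fu X_2)\fu V\to W$ gives a horizontal family of
invariant forms on $X_1\otimes X_2\otimes V\otimes D(W)$, with the modules
placed at $z,1,0,\infty$. Its expansion at $z=1$ is obtained by inserting into
the form $f$ a series $\mathcal Y(x_1,z-1)x_2$ in powers and logarithms of
$z-1$. These series do not depend on $V$ and $W$, and their coefficients span
$X_1\fu X_2$. Composing $f$ with the braiding of $X_1$ and $V$ amounts to
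continuing the family around $z=0$.

\smallskip
(F3) Each generalized eigenspace of $L_0$ in $X\fu\Irr(M)$ is a subquotient of
some $E\otimes M$.

\smallskip
Since $\cB$ is rigid, $\fu$ is exact in both variables. Define the internal Hom
$[V,W]$, an ind-object of $\cB$, by
\[
\Hom(X,[V,W])=\Hom(X\fu V,W).
\]
It is left exact in each variable, $[V,V]$ is an algebra, and
\begin{equation}\label{inner}
[X\fu V,\,X'\fu W]=X'\otimes[V,W]\otimes X^*.
\end{equation}

The braiding of $E^{[1]}$ with any object of $\cB$ is the flip. So by (F2) the
operators $m_{E^{[1]},V}$ are multiplicative in $E$, and
$m_{E^{[1]},X\fu V}$ is identified with $1_X\fu m_{E^{[1]},V}$. Regard
$\CC[G]$, with the conjugation action, as an ind-object of $\cB$ by Frobenius
pullback. We obtain an action $\CC[G]\fu V\to V$ under which $m_{E^{[1]},V}$ is
the tautological element of $\End(E)\otimes\CC[G]$. This action is natural in
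$V$ and commutes with fusion. Hence each $[V,W]$ is a $\CC[G]$ module and
composition is bilinear. An invariant ideal which annihilates $V$ annihilates
every subquotient of $X\fu V$.

\begin{lemma}\label{class}
Let $V$ be irreducible. The product of two nonzero subobjects of $[V,V]$ is
nonzero. The kernel of $\CC[G]\to[V,V]$ is the ideal of the closure of a
conjugacy class $C(V)$.
\end{lemma}

\begin{proof}
For a nonzero subobject $N\subset[V,V]$ the map $N\fu V\to V$ is onto. This
gives the first assertion. So the kernel is $G$-prime, and hence prime because
$G$ is connected. The invariants $\CC[G]^G$ act through $\End(V)=\CC$.
Therefore the zero set of the kernel lies in one fiber of $G\to G/\!/G$, and
such a fiber is a finite union of conjugacy classes.
\end{proof}

For irreducible $W$ and $W'$ we write
\[
W\preceq W'\quad\text{if}\quad[W,W']\neq0 .
\]
Equivalently, $W'$ is a quotient of some $X\fu W$, or $W$ embeds in some
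$X\fu W'$. This is a preorder, and $W\preceq W'$ implies $C(W)=C(W')$. Its
equivalence classes will be called \emph{cells}.

We turn to the quantum group. Let $u$ be the small quantum group and $\St\in\cB$
the Steinberg module. The projective objects of $\cB$, such as $\St\otimes X$,
are tilting and are projective over $u$. Fix one of them, $P$, which is a
generator over $u$. The Hopf algebra $\CC_\zeta[G]$ of matrix coefficients of
$\cB$ contains $\CC[G]$ as a central Hopf subalgebra, and it is locally free of
rank $\ell^{\dim\g}$ over it \cite{DL,AG}.

Fix $g\in G$, with conjugacy class $C$ and centralizer $Z$. Let $J\subset\CC[G]$
be the ideal of $\overline C\setminus C$. Denote by $\cB_Z$ the category of
finite dimensional comodules over $\CC_\zeta[G]\otimes_{\CC[G]}\CC[Z]$. By a
\emph{sheaf} on $\overline C$ we mean an ind-object $N$ of $\cB$ with a
compatible structure of finitely generated $\CC[\overline C]$ module. Its fiber
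$N_g$ belongs to $\cB_Z$.

\begin{lemma}\label{fiber}
\textup{(1)} For $N,N'\in\cB_Z$ the space $\Hom_u(N,N')$ is a rational $Z$
module with invariants $\Hom_{\cB_Z}(N,N')$, compatibly with compositions and
tensor products. Consequently $Z$ acts on the set of $u$ submodules of $N$,
compatibly with morphisms and tensor products, and the fixed points are the
subobjects of $N$.

\textup{(2)} The functor $N\mapsto N_g$ is exact on sheaves, and $N_g=0$ if and
only if a power of $J$ kills $N$. Each subobject of $N_g$ is the fiber of a
subsheaf, and
\[
\Hom_{\cB_Z}(X,N_g)=\Hom(X,\Gamma(C,N)).
\]

\textup{(3)} Each object of $\cB_Z$ is a quotient, and also a subobject, of an
object of $\cB$.
\end{lemma}

\begin{proof}
The $u$ invariants of a comodule form a comodule over the central Hopf
subalgebra $\CC[Z]$, see \cite{AG}. This gives the first assertion. By Morita
theory, $\Hom_u(P,-)$ then identifies $\cB_Z$ with the category of $Z$
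equivariant $\End_u(P)$ modules, and $u$ submodules with $\End_u(P)$
submodules. This proves (1).

The same functor identifies sheaves with $G$ equivariant coherent sheaves of
$\End_u(P)$ modules on $\overline C$. Part (2) and the first half of (3) become
standard facts about equivariant sheaves on the quasi-affine variety $C=G/Z$.
The second half of (3) follows by duality.
\end{proof}

\begin{lemma}\label{moment}
Let $V$ be irreducible, let $g=g(\chi)\in C(V)$, and let $A=[V,V]_g$. There is
an algebra homomorphism $\mu\colon U_\chi\to A$ such that
\begin{equation}\label{mm}
\mu(x)\,a=\sum(x_{(1)}a)\,\mu(x_{(2)}),\qquad x\in U_\zeta,\ a\in A,
\end{equation}
where $U_\zeta$ acts on $A$ through $u$.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the reflection equation algebra of $\cB$. As a $\CC[G]$
module it is $\CC_\zeta[G]$. The matrix coefficients of \eqref{mon} define a
quantum moment map $\mathcal R\to[V,V]$, see \cite{BBJ,Sa}. This means that it
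is a homomorphism satisfying \eqref{mm}, where $\mathcal R$ is mapped to
$U_\zeta$ by the matrix coefficients of $R_{21}R$. So it suffices to show that
the induced map $\mathcal R_g\to U_\chi$ is bijective.

Both sides have dimension $\ell^{\dim\g}$. The coefficients at extremal vectors
of Weyl modules give the elements $K_{2\nu}$, or their inverses, for dominant
$\nu\in Q$. Since $\ell$ is odd and the $K_\nu^\ell$ are scalars, the image
contains all $K_\nu$. The adjacent coefficients of the Weyl module of highest
weight $2\rho$ then give all $E_i$ and $F_i$.
\end{proof}

\section{The categories $\cK(V)$}

In this section we prove the following reduction.

\begin{proposition}\label{reduction}
Theorem \ref{main} holds for $V$ under the following two conditions.

\textup{(A)} For all irreducible $W,W'\in\gen V$, the $\CC[G]$ module $[W,W']$
is finitely generated.

\textup{(B)} Some irreducible $V'\preceq V$ is minimal, that is, $W\preceq V'$
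implies $V'\preceq W$.
\end{proposition}

Assume (A). We put $C=C(V)$, $g=g(\chi)$, $\cA=[V,V]$ and $A=\cA_g$. By left
exactness, $[V,W]$ is a sheaf on $\overline C$ for every $W\in\gen V$.

A module in $\gen V$ is small exactly when a power of $J$ annihilates it. Small
modules are stable under fusion. By adjunction, $X\fu V$ has no nonzero small
submodules or quotients. In particular $[V,W]=0$ for small $W$. Since
$J\fu V\to V$ is onto, none of the sheaves $[V,W]$ has $J$ torsion.

Let $\cD$ be the category of right $A$ modules in $\cB_Z$. We call its objects
$X\otimes A$ \emph{free}.

\begin{lemma}\label{semis}
The algebra $A$ is semisimple. There are a subgroup $H\subset Z$ of finite
index, an action of $H$ on $\Umod$, and an equivalence $\cD\cong\Umod^H$
which commutes with tensoring by $\cB$.
\end{lemma}

\begin{proof}
By \eqref{mm} the action of $u$ on $A$ is inner, so every ideal of $A$ is a $u$
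submodule. By Lemma \ref{fiber}(1), $Z$ acts on the ideals and respects their
products. Hence it fixes the radical, which is therefore the fiber of a
subsheaf $N\subset\cA$. A power of $N$ has zero fiber, so it vanishes. By Lemma
\ref{class}, $N=0$. Thus $A=\prod_i\End(L_i)$.

The group $Z$ permutes the factors transitively, since two orbits would give two
nonzero subsheaves with zero product. Let $H$ be the stabilizer of one factor
$\End(L)$.

Let $N$ be a right $A$ module in the category of $u$ modules. By \eqref{mm},
\[
x\cdot n=\sum(x_{(1)}n)\,\mu(x_{(2)})
\]
is an action of $U_\chi$ which commutes with $A$. The action of $u$ is recovered
as $n\mapsto\sum(x_{(1)}\cdot n)\mu(Sx_{(2)})$. In this way such modules are the
same as $(U_\chi,A)$ bimodules, that is, as families of $U_\chi$ modules
$N\otimes_AL_i$. This identification commutes with tensoring by $\cB$.

The module $P\otimes A$ is a projective generator of this category, and its
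endomorphism algebra is $\prod_i\End_{U_\chi}(P\otimes L_i)$. As in Lemma
\ref{fiber}, $\cD$ is the category of $Z$ equivariant modules over this
algebra. These are the same as $H$ equivariant modules over the factor
$\End_{U_\chi}(P\otimes L)$. So we may take $\Pi=P\otimes L$.
\end{proof}

\begin{lemma}\label{homs}
The rule $\HH(W)=[V,W]_g$ defines a left exact $\cB$ module functor
$\HH\colon\cK(V)\to\cD$, and
\begin{equation}\label{adj}
\Hom_{\cK(V)}(X\fu V,W)=\Hom_\cD(X\otimes A,\HH W).
\end{equation}
\end{lemma}

\begin{proof}
Let $W_0\subset W$ be annihilated by $J^k$. The action $J^k\fu W\to W$ factors
through $J^k\fu(W/W_0)$. Hence the injection $[V,W]\to[V,W/W_0]$ has cokernel
killed by $J^k$. If instead $W/W_0$ is small, then $[V,W_0]=[V,W]$. So $\HH$
inverts the morphisms with small kernel and cokernel, and it descends to
$\cK(V)$.

To prove \eqref{adj} we may assume that $W$ has no nonzero small submodule. Put
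$N=[V,W]$. The two sides are $\Hom(X,N)$ and $\Hom(X,\Gamma(C,N))$. So we must
show that the inclusion $N\subset\Gamma(C,N)$ is an equality.

Let $Y\subset\Gamma(C,N)$ be a finite dimensional subobject, and choose $k$ with
$J^kY\subset N$. Let $I\subset J^k$ be a finite dimensional invariant subspace
generating $J^k$. The action $p\colon I\fu V\to V$ is onto. Multiplication
$Y\otimes I\to N$ gives a map $q\colon(Y\otimes I)\fu V\to W$. The identity
$a'(ay)=a(a'y)$, for $a,a'\in I$ and $y\in Y$, shows that $I$ annihilates
$q(Y\fu\ker p)$. This submodule of $W$ is small, hence zero. So $q$ factors
through $Y\fu V$. We get a map $r\colon Y\to N$ with $a\,r(y)=ay$ for all
$a\in I$. Since $I$ has no common zeros on $C$, $r(y)=y$.
\end{proof}

\begin{lemma}\label{left}
The functor $\HH$ has an exact left adjoint $\TT$, and $\HH\TT\cong\mathrm{id}$.
\end{lemma}

\begin{proof}
By Lemma \ref{fiber}(3) each $N\in\cD$ is a quotient of a free module. It also
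embeds in a free module. Indeed $A$ is semisimple, so evaluation embeds $N$ in
$Y\otimes A$, where $Y\in\cB_Z$ is dual to $\Hom_A(N,A)$, and $Y$ embeds in an
object of $\cB$. By \eqref{adj} and free presentations, the left adjoint $\TT$
exists and $\TT(X\otimes A)=X\fu V$.

We claim that $\TT$ preserves exact sequences $F_1\to F_2\to F_3$ of free
modules. The image of such a sequence is represented by a complex
\[
W_1\xrightarrow{\ \varphi\ }W_2\xrightarrow{\ \psi\ }W_3,\qquad W_i=X_i\fu V,
\]
in $\cM$. By \eqref{inner}, $[W_i,W_j]_g=\Hom_A(F_i,F_j)$. Consider the subsheaf
\[
N'=\varphi\circ[W_2,W_1]+[W_3,W_2]\circ\psi\subset[W_2,W_2].
\]
Since $A$ is semisimple, the fiber of $N'$ contains the identity of $F_2$. Hence
$N'\supset J^k\cdot1$ for some $k$. The action of $N'$ maps $\ker\psi$ into the
image of $\varphi$. So the homology is small, which proves the claim.

Apply the claim to a presentation $F_1\to F_2\to N$ followed by an embedding
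$N\to F_3$. It shows that $\TT$ preserves embeddings into free modules, and
hence all embeddings. So $\TT$ is exact. The unit $\mathrm{id}\to\HH\TT$ is
invertible on free modules. It is invertible in general because each object is
the kernel of a map of free modules.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reduction}]
Suppose first that $V$ itself is minimal. Let $N\in\cD$ be simple. Then $\TT N$
is represented by a nonzero submodule of some $X\fu V$. Choose an irreducible
submodule $W$ of it. We have $W\preceq V$, so $V\preceq W$ and $\HH W\ne0$.
Hence $\HH W=\HH\TT N=N$, and the identity of $\TT N$ factors through $W$.

Thus the exact and fully faithful functor $\TT$ preserves simple objects. By
induction on the length, its image is closed under subquotients. The image
contains every $X\fu V$, so $\TT$ is an equivalence with inverse $\HH$.

In general, apply this to the module $V'$ from (B). It shows that the simple
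object $V$ of $\cK(V')$ embeds in some $X\fu V'$. So $V\preceq V'$, and $V$ is
minimal too.

Lemma \ref{semis} now gives the equivalence in Theorem \ref{main}, with
\[
F(W)=[V,W]_g\otimes_AL .
\]
A simple equivariant module is completely reducible over $U_\chi$, because $H$
preserves the radical of $\End(\Pi)$.
\end{proof}

\section{Monodromy in the affine category $\cO$}

In this section $\f=\h$. We work in the subcategory $\Aff(\cO)_\kappa$, which
is stable under fusion by (F3). Let $\Delta(\mu)$ and $\nabla(\mu)$ be the affine
Verma and dual Verma modules whose highest weight restricts to $\mu-\rho$ on
$\h$. Let $\mathsf N$ be the nilpotent part of $L_0$. It commutes with $\gt$.

Let the derivation of $\gt$ act by $\mathsf N-L_0$. Then our modules belong to
the usual category $\cO$ of the Kac--Moody algebra, and its Casimir operator
acts as $2\kappa\mathsf N$. Write $\hat\mu$ for the $\rho$-shifted highest weight
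of $\Delta(\mu)$.

We recall the structure of the blocks \cite{KT,F1,F2}. The weights of a block
form an orbit of the integral Weyl group through an antidominant weight
$\hat\lambda$. The block is a highest weight category for the Bruhat order. Its
only irreducible Verma module is $\Delta(\lambda)$. This module is the socle of
every Verma module of the block and occurs in it once.

\begin{lemma}\label{flags}
If $X$ is tilting and $\Delta(\lambda)$ is irreducible, then
$X\fu\Delta(\lambda)$ is tilting. For all $X$ and $\mu$ we have, in the
Grothendieck group,
\begin{equation}\label{K0}
[X\fu\Delta(\mu)]=\sum_\nu\dim X_\nu\,[\Delta(\mu+\nu)].
\end{equation}
\end{lemma}

\begin{proof}
Let $X=\Ind(E)$. By (F1), $\Hom(X\fu\Delta(\mu),W)$ is dual to the coinvariants
of $\mathfrak b+t\g[t]$ in $E\otimes\CC_{\mu-\rho}\otimes D(W)$. Here
$\mathfrak b$ is the Borel subalgebra, and currents act on $E$ by evaluation at
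$1$. Over this Lie algebra $D(\nabla(\mu'))$ is induced from a character of
$\h$. So our functor of $W$ is exact on modules with a dual Verma flag, and its
value on $\nabla(\mu')$ has dimension $\dim E_{\mu'-\mu}$.

Embedding $\nabla(\mu')$ in an injective object of a large truncation, we get
$\Ext^1(X\fu\Delta(\mu),\nabla(\mu'))=0$. Hence $X\fu\Delta(\mu)$ has a Verma
flag with multiplicities \eqref{K0}. By exactness, \eqref{K0} holds for all $X$,
and fusion with a tilting object preserves Verma flags. By adjunction it also
preserves dual Verma flags.
\end{proof}

Let $n(\mu)$ be the number of positive real roots $\beta$ with
$\langle\hat\mu,\beta^\vee\rangle\in\ZZ_{>0}$.

\begin{lemma}\label{jordan}
If $\Delta(\mu)$ occurs in a Verma flag of a tilting module $T$, then
$\mathsf N^{n(\mu)}\ne0$ on $T$.
\end{lemma}

\begin{proof}
Write $\hat\mu=w\hat\lambda$ with $\hat\lambda$ antidominant and $w$ of minimal
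length $l(w)$ in the integral Weyl group. Then $n=n(\mu)=l(w)$. Increasing $w$,
we may assume that $T$ is indecomposable with highest weight $\mu$.

We use the deformed category $\cO$ of \cite{F1,F2}. Its base $(S,\fm)$ is the
local ring at $0$ of the dual of the affine Cartan subalgebra. Weights are
regarded as elements of $S$ by the invariant form. By \cite[Theorem 3.6]{F2},
the action on Verma modules identifies the center of the deformed block with the
ring of functions $x\hat\lambda\mapsto z(x)\in S$ such that
$z(s_\beta x)\equiv z(x)\bmod\beta$ for all integral roots $\beta$. Up to an
element of $\fm$, the Casimir operator is twice the function
\[
\omega(x)=x\hat\lambda-\hat\lambda .
\]

The center contains the Schubert classes $\xi^y$ of \cite{KK}, indexed by the
minimal coset representatives. We have $\xi^y(x)=0$ unless $y\le x$, and
$\xi^w(w)$ is the product $e$ of the $n$ roots counted by $n(\mu)$. The function
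$\omega$ is a combination of the classes of degree one with positive
coefficients. By the Chevalley formula, $\omega^n=\sum c_y\xi^y$, where $c_y$ is
homogeneous of degree $n-l(y)$ and $c_w>0$.

Let $\cP$ be the projective cover of $\Delta_S(\lambda)$ in the truncation
$x\le w$ of the deformed block. By the above, $\mathsf N^n$ acts on $\cP/\fm\cP$
as a nonzero multiple of $\xi^w$. Each Verma module of the truncation occurs
once in a flag of $\cP$, and $\Delta_S(\mu)\subset\cP$. The $S$ modules
$\Hom(\cP,\Delta_S(\mu))$ and $\Hom(\cP,\nabla_S(\mu))$ are free of rank one and
commute with reduction modulo $\fm$. Let $\varphi$ and $\pi$ be generators.

The map $\pi$ is onto, since $\nabla(\mu)$ has top $\Delta(\lambda)$. So we can
assume that $\pi$ restricts to the canonical map
$c\colon\Delta_S(\mu)\to\nabla_S(\mu)$. The map $\varphi$ restricts to a scalar
$a$ on $\Delta_S(\mu)$. Then $c\varphi=a\pi$, so $a$ kills the cokernel of $c$.
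By the Kac--Kazhdan formula, $c$ is degenerate along the hyperplane of each of
our $n$ roots. Hence $e$ divides $a$.

On the other hand $\xi^w$ maps $\cP$ to $\Delta_S(\mu)$, so $\xi^w=b\varphi$ with
$ba=e$. Thus $b$ is a unit. We conclude that $\mathsf N^n$ is a nonzero map from
$\cP/\fm\cP$ to its submodule $\Delta(\mu)$.

Finally, lift $\pi$ along $T\to\nabla(\mu)$ to a map $\cP/\fm\cP\to T$. It is
nonzero on $\Delta(\mu)$. Since $T$ has a Verma flag, it is injective on
$\Delta(\mu)$. So $\mathsf N^n\neq0$ on $T$.
\end{proof}

Each coset of $Q$ in $\h^*$ contains a weight $\lambda$ such that
$V_0=\Delta(\lambda)$ is irreducible. We fix one. By Lemma \ref{flags},
$\gen{V_0}$ contains $\Delta(\mu)$ and $\nabla(\mu)$ for all
$\mu\in\lambda+Q$.

\begin{proposition}\label{regular}
$C(V_0)$ is the regular conjugacy class with semisimple part $s=s_\lambda$.
\end{proposition}

\begin{proof}
Let $g\in C(V_0)$. We first find its semisimple part. Fix $E$ and $c\in\CC^*$.
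Let $r$ and $r'$ be the multiplicities of $c$ as an eigenvalue of $g$ and of $s$
on $E$. For $W\in\gen{V_0}$, let $E_c(W)$ be the generalized $c$ eigenspace of
the monodromy on $E^{[1]}\fu W$. This is an exact functor. The scalars by which
$\theta$ acts on $\Delta(\mu+\ell\nu)$ and $\Delta(\mu)$ have ratio $\nu(s)$, for
$\mu\in\lambda+Q$ and $\nu\in Q$. So \eqref{K0} gives
\[
[E_c(\Delta(\mu))]=\sum_{\nu(s)=c}\dim E_\nu\,[\Delta(\mu+\ell\nu)].
\]
Let $\delta(W)$ be the number of composition factors of $W$ which are Verma
modules. It equals $1$ on each $\Delta(\mu)$. Hence $\delta(X\fu V_0)=\dim X$ and
$\delta(E_c^n(V_0))=(r')^n$.

Now $E_c^n(V_0)$ is the image of $p^{\otimes n}$, where
$p\in\End(E)\otimes\CC[\overline{C(V_0)}]$ is a spectral projector of rank $r$.
This operator kills the isotypic components of $E^{\otimes n}$, for the
symmetric group, whose Young diagrams have more than $r$ rows. The other
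components have total dimension at most $r^n$ times a polynomial in $n$. So
$r'\le r$. Summing over $c$ gives $r'=r$. Thus $g$ and $s$ have the same trace
on every $E$, and we may assume that $g=s\exp(e)$ with $e\in\g^s$ nilpotent.

Let $h\in\h$ be the dominant characteristic of $e$ in $\g^s$, and let
$2\rho_s^\vee$ be the sum of the positive coroots of $\g^s$. For $\nu\in Q$, let
$E$ be irreducible with extremal weight $\nu$, and consider the tilting module
\[
T=E^{[1]}\fu W,\qquad W=\St\fu V_0 .
\]
Below, the constants $c_i$ do not depend on $\nu$. Since $\theta=1$ on
$E^{[1]}$, the operator $\theta_T$ is the product of the commuting operators
$m_{E^{[1]},W}$ and $1\fu\theta_W$. The first one satisfies the minimal
polynomial of $g$ on $E$. Therefore
\begin{equation}\label{upper}
\mathsf N^k=0\ \text{ on } T\quad\text{for}\quad k>|\nu|\,|h|+c_1 .
\end{equation}

For a root $\alpha$ of $\g$ we have $2\kappa/(\alpha,\alpha)=-\ell/b_\alpha$,
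where $b_\alpha$ is a positive integer prime to $\ell$. Let
$\mu=\lambda+\ell\nu$. The pairing of $\hat\mu$ with the coroot of
$\g_\alpha t^j$ is
\[
\langle\lambda,\alpha^\vee\rangle+\ell\langle\nu,\alpha^\vee\rangle-j\ell/b_\alpha .
\]
If $\alpha(s)=1$, then $b_\alpha\langle\lambda,\alpha^\vee\rangle\in\ZZ$, so the
pairing is an integer for all $j$ in one residue class modulo $b_\alpha$. It is
then a positive integer for at least $\langle\nu,\alpha^\vee\rangle-c_2$
positive values of $j$. Hence
$n(\mu)\ge\langle\nu,2\rho_s^\vee\rangle-c_3$.

The module $\Delta(\mu)$ occurs in $T$. So Lemma \ref{jordan} and \eqref{upper}
give $\langle\nu,2\rho_s^\vee\rangle\le|\nu|\,|h|+c_4$ for all $\nu\in Q$, and
therefore $|h|\ge|2\rho_s^\vee|$. The simple roots of $\g^s$ take the values
$0,1,2$ on $h$, and fundamental coweights have nonnegative scalar products. This
forces $h=2\rho_s^\vee$. So $e$ is regular in $\g^s$.
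\end{proof}

\begin{proposition}\label{fgO}
The $\CC[G]$ modules $[\Delta(\mu),\nabla(\mu')]$ are finitely generated.
\end{proposition}

\begin{proof}
We begin with $[V_0,V_0]$. Let $C=C(V_0)$ and $\cF=\Hom_u(P,[V_0,V_0])$. By Lemma
\ref{class}, $\cF$ is a torsion free equivariant $\CC[\overline C]$ module. Since
$V_0=\nabla(\lambda)$, Lemma \ref{flags} gives
\[
\dim\Hom_G(E,\cF)=\dim(E^{[1]}\otimes P)_0\le\dim P\cdot\dim E_0 .
\]
For a $G$ module, let the subscript $\le t$ denote the sum of the isotypic
components with highest weights of length at most $t$. The multiplicities
$\dim E_0$ are those of the functions on the quotient of $G$ by a maximal torus.
By Proposition \ref{regular} this quotient has the same dimension as $C$. Hence
$\dim\cF_{\le t}=O(t^{\dim C})$.

On the other hand $\dim\CC[\overline C]_{\le t}\ge\epsilon\,t^{\dim C}$ for some
$\epsilon>0$. So the rank of a free submodule of $\cF$ is bounded. Thus $\cF$
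embeds in the sections of a vector bundle of finite rank on $C$. The boundary of
$C$ has codimension at least two, so these sections are finitely generated.
Hence $\cF$ and $[V_0,V_0]$ are finitely generated.

In general we may assume that $\mu,\mu'\in\lambda+Q$, since the module is zero
for weights in different cosets. Testing on projective objects of $\cB$, we see
that $[W,W']$ is exact in each variable when $W$ has a Verma flag and $W'$ has a
dual Verma flag. By Lemma \ref{flags}, $[\Delta(\mu),\nabla(\mu')]$ is therefore
a subquotient of $[X\fu V_0,X'\fu V_0]$ for suitable tilting $X$ and $X'$. Now
apply \eqref{inner}.
\end{proof}

\begin{corollary}\label{caseO}
Theorem \ref{main} holds for irreducible highest weight modules. Those with
weights in a given coset of $Q$ form finitely many cells.
\end{corollary}

\begin{proof}
For irreducible $W$ and $W'$, the module $[W,W']$ embeds in some
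$[\Delta(\mu),\nabla(\mu')]$. This gives (A). By (F1),
$\Hom(X\fu W,W')\cong\Hom(X\fu D(W'),D(W))$. The twist of $D(W)$ by the
Chevalley automorphism of $\g$ is $W$, and likewise for $W'$. So the relation
$\preceq$ is symmetric, which gives (B).

The irreducible modules in question lie in $\gen{V_0}$, so only finitely many
classes $C$ occur. By \eqref{K0} they span the module $\ZZ[Q]$ over the
Grothendieck ring of $\cB$, which is the ring of Weyl group invariants in
$\ZZ[Q]$. This module is Noetherian, and the objects of each $\gen V$ span a
submodule. Hence, for fixed $C$, finitely many categories $\gen{V_i}$ with
$C(V_i)=C$ contain all irreducible modules of class $C$. By the proof of
Proposition \ref{reduction}, each such module lies in the cell of some $V_i$.
\end{proof}

\section{Finiteness properties of the categories $\Aff(\GF)_\kappa$}

We now verify (A) and (B) for arbitrary $\f$. We use standard facts on
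Harish-Chandra bimodules from \cite{BG,J}. For $M,M'\in\GF$ the bimodule
$\cL(M,M')$ has finite length, so it is finitely generated on each side.

For $X\in\cB$, let $\mathsf Z(X)$ be the space of coinvariants of $X$ under the
$\g$ valued functions which are regular away from $1$ and vanish at $0$ and
$\infty$. Evaluation at these two points makes it a $U(\g)$ bimodule, the
Frenkel--Zhu bimodule \cite{FZ}. For a Harish-Chandra bimodule $B$, define an
ind-object $\Phi(B)$ of $\cB$ by
\[
\Hom(X,\Phi(B))=\Hom(\mathsf Z(X),B).
\]
The functor $\Phi$ is left exact. By (F1) and Frobenius reciprocity,
\begin{equation}\label{zhu}
[\Ind(M),\Coind(M')]=\Phi(\cL(M,M')).
\end{equation}
Here a morphism $f$ corresponds to the map $f^0\colon X\to\cL(M,M')$ obtained by
restricting the invariant form to $X\otimes M\otimes M'^d$.

The next two lemmas show that the structures we need on \eqref{zhu} depend only
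on the bimodule. In both, $M_1$ and $M_1'$ may be admissible for a different
subalgebra.

\begin{lemma}\label{linear}
Let $B\subset\cL(M,M')$ be a subbimodule and $\varphi\colon B\to\cL(M_1,M_1')$ a
bimodule map. Then $\Phi(B)$ is a $\CC[G]$ submodule of \eqref{zhu}, and
$\Phi(\varphi)$ is $\CC[G]$ linear.
\end{lemma}

\begin{proof}
The module structure is determined by the operators $f\mapsto f\circ m$ on the
morphisms $f$ from $E^{[1]}\otimes X$ to \eqref{zhu}, where $m$ is the monodromy
of $E^{[1]}$. By (F2), the function
\[
z\mapsto(f\circ m)^0\big(\mathcal Y(x_1,z-1)x_2\big)
\]
is the analytic continuation of $z\mapsto f^0(\mathcal Y(x_1,z-1)x_2)$ along a
fixed loop. For given $x_1$ and $x_2$ both functions take values in finitely many
$G$ isotypic components of $\cL(M,M')$, hence in a finite dimensional space.
Continuation preserves linear subspaces and commutes with linear maps. Since the
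coefficients of $\mathcal Y$ span $E^{[1]}\fu X$, the lemma follows.
\end{proof}

\begin{lemma}\label{descent}
Let $M,M',M_1,M_1'$ be irreducible, and let a bimodule $B$ be embedded in both
$\cL(M,M')$ and $\cL(M_1,M_1')$. Then
\[
\Phi(B)\cap[\Irr(M),\Irr(M')]=\Phi(B)\cap[\Irr(M_1),\Irr(M_1')].
\]
\end{lemma}

\begin{proof}
We may assume that $B\ne0$. The rings $R=U(\g)/\Ann M$ and $R'=U(\g)/\Ann M'$
are prime and Noetherian. Let $K$ and $K'$ be their Goldie quotient rings. We
will use the following remark: a bimodule which is torsion on one side and
finitely generated on the other is killed, on the first side, by a nonzero
ideal. Since $M$ and $M'$ are irreducible and faithful, it shows that $B$ is
torsion free on both sides. In particular $B$ determines $R$ and $R'$.

Regular elements of $R$ act injectively, hence bijectively, on the finite length
$K'$ module $K'\otimes_{R'}B$. So this is a right $K$ module, and it is injective
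over $R$. In the same way $B\otimes_RK$ is injective over $R'$.

In degree $n$, the canonical map $\Ind(M)\to\Coind(M)$ is a matrix $c_n$ over
$U(\g)$ which does not depend on $M$. Let $f\colon X\to\Phi(B)$. Each $x\in X$
gives a map $y$ from the degree $n$ part of $\Ind(M)$ to the degree $k$ part of
$\Coind(M')$. By invariance, $y$ is a matrix over $B$ which is computed from
$f^0$ by formulas independent of $M$ and $M'$. By (F1), $f$ lands in
$[\Irr(M),\Irr(M')]$ if and only if each $y$ vanishes on the kernel of $c_n$ and
takes values in the image of $c_k$. We claim that these two conditions are
equivalent, respectively, to
\begin{equation}\label{intrinsic}
\begin{aligned}
yv&=0\quad\text{for all columns $v$ over $R$ with $c_nv=0$},\\
v'y&=0\quad\text{for all rows $v'$ over $R'$ with $v'c_k=0$}.
\end{aligned}
\end{equation}
As \eqref{intrinsic} involves only $B$, the claim proves the lemma.

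The conditions \eqref{intrinsic} are clearly necessary. Conversely, consider the
rows over $B$ which satisfy the first one, modulo the rows of the form $y'c_n$.
Since $c_n$ is $G$ equivariant, they form a Harish-Chandra bimodule. It is torsion
on the left, because $K'\otimes_{R'}B$ is injective over $R$. So a nonzero ideal
$\fa'\subset R'$ kills it. Then $\fa'y(\ker c_n)=0$, and so $y(\ker c_n)=0$.

Symmetrically, the second condition gives a nonzero ideal $\fa\subset R$ such
that $ya$ has the form $c_ky'$ for each $a\in\fa$. Since $\fa M=M$, the values of
$y$ lie in the image of $c_k$.
\end{proof}

The last lemma is a form of Duflo's theorem which is essentially due to Joseph,
cf.\ \cite{J}. We include the argument.

\begin{lemma}\label{duflo}
Let $M\in\GF$ be irreducible, with regular dominant infinitesimal character
$\lambda$. There exist an irreducible highest weight $\g$ module $L$ with
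$\Ann L=\Ann M$ and an embedding of bimodules $\cL(L,L)\subset\cL(M,M)$.
\end{lemma}

\begin{proof}
Let $\fa$ be the smallest nonzero ideal of $R=U(\g)/\Ann M$. Let $L$ be the
tensor product over $U(\g)$ of $\fa$ with the Verma module of highest weight
$\lambda-\rho$. By the Bernstein--Gelfand equivalence, $L$ is irreducible,
$\Ann L=\Ann M$, and $\cL(L,L)$ is the endomorphism ring of the right $R$ module
$\fa$. This is a subring of the Goldie quotient ring of $R$. By the remark in
the previous proof, $\fa\,\cL(L,L)\subset R$.

Let $q\in\cL(L,L)$ act on $M=\fa M$ by $q\sum a_im_i=\sum(qa_i)m_i$. This is well
defined: if $\sum a_im_i=0$, then the right side is killed by $\fa$, so it
vanishes. The action is faithful because $R$ acts faithfully.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first check (A). Choose a composition series of $\cL(M,M')$. Each of its
factors embeds in a bimodule $\cL(M_1,M_1')$ with $M_1$ a Verma module and $M_1'$
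a dual Verma module \cite{BG}. By Lemma \ref{linear}, the module \eqref{zhu} has
a finite filtration whose quotients embed in modules
$[\Delta(\mu),\nabla(\mu')]$. It is finitely generated by Proposition \ref{fgO},
and so is its submodule $[\Irr(M),\Irr(M')]$.

For (B) it suffices to show that $\gen V$ meets only finitely many cells. Let
$V=\Irr(M)$. By (F3), each irreducible module in $\gen V$ is $\Irr(M')$ for a
composition factor $M'$ of some $E\otimes M$. Choose a regular dominant $\lambda$
in the $Q$ coset of the infinitesimal character of $M$.

Only finitely many such factors, say $M_1,\dots,M_k$, have infinitesimal character
$\lambda$. Indeed, there are finitely many indecomposable projective functors
between two given infinitesimal characters \cite{BG}, and they preserve $\GF$.
For dominant $\mu\in\lambda+Q$, let $T_\mu$ be the translation functor from
$\lambda$ to $\mu$. It takes an irreducible module to an irreducible module or to
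zero \cite{BB}. Translating $M'$ to $\lambda$ and back, we see that
$M'=T_\mu M_j$ for some $\mu$ and $j$.

Fix $j$, and let $L$ be given by Lemma \ref{duflo} for $M_j$. Since the
annihilators agree, $T_\mu L\ne0$ exactly when $T_\mu M_j\ne0$. Applying
translation functors on both sides gives embeddings
\[
\cL(T_\mu L,T_{\mu'}L)\subset\cL(T_\mu M_j,T_{\mu'}M_j).
\]
By Lemma \ref{descent},
\[
\Irr(T_\mu L)\preceq\Irr(T_{\mu'}L)\quad\Longrightarrow\quad
\Irr(T_\mu M_j)\preceq\Irr(T_{\mu'}M_j).
\]
By Corollary \ref{caseO}, the modules $\Irr(T_\mu M_j)$ therefore lie in finitely
many cells. This proves (B), and Proposition \ref{reduction} completes the
proof.
\end{proof}

\section{The conjugacy classes $C(V)$}

It remains to prove Theorem \ref{second}.

\begin{proof}[Proof of part \textup{(1)}]
By the proof of (A), $[V,V]$ has a finite filtration whose quotients embed in
modules $[\Delta(\mu),\nabla(\mu')]$ with $\mu$ conjugate to $\lambda$. By
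Proposition \ref{regular} these are supported on the elements whose semisimple
part is conjugate to $s_\lambda$.
\end{proof}

\begin{proof}[Proof of part \textup{(2)}]
By part (1), $C(V)=\exp\OO'$ for a nilpotent orbit $\OO'$. Put $B=\cL(M,M)$.
Since $V=\Ind(M)=\Coind(M)$, we have $\cA=[V,V]=\Phi(B)$. We regard characters as
infinite combinations of Weyl characters, and we pair them so that the Weyl
characters are orthonormal.

A Weyl module $\Ind(E)$ is free over the Lie algebra used to define $\mathsf Z$.
Also $\mathsf Z(\Ind E)=E\otimes U(\g)$ is a projective Harish-Chandra bimodule.
So for projective $X\in\cB$ we get
\[
\langle\ch X,\ch B\rangle=\dim\Hom(X,\cA)=\langle\ch X,\ch\cA\rangle .
\]
Taking $X=\St\otimes X'$ for all $X'$ gives
\begin{equation}\label{chars}
\ch\St\cdot\ch B=\ch\St\cdot\ch\cA .
\end{equation}

Let $\tilde G$ be the simply connected cover of $G$. Refining the socle filtration
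of $\cA$ over $u$, we get a finite filtration with quotients
$L_i\otimes\cF_i^{[1]}$. Here the $L_i$ are restricted irreducible modules, and
the $\cF_i$ are $\tilde G$ equivariant coherent sheaves on $\overline{\OO'}$. Thus
\[
\ch\cA=\sum\ch L_i\cdot\psi^\ell(\ch\cF_i),\qquad
\dim\cA_g=\sum\dim L_i\cdot\rk\cF_i,
\]
where $\psi^\ell$ is the Adams operation.

For a closed invariant subset $Y$ of the nilpotent cone, let $K(Y)$ be the
Grothendieck group of $\tilde G$ equivariant coherent sheaves on $Y$. It is
spanned by graded sheaves, and its elements are determined by their characters
\cite{B2}. Put
\[
\vartheta=\prod_\beta\big(1+e^\beta+\dots+e^{(\ell-1)\beta}\big),
\]
the product being over the weights of $\g$ with multiplicities. We claim that for
a sheaf $\cF$ on $\overline{\OO'}$, the character
$\vartheta\cdot\psi^\ell(\ch\cF)$ belongs to an element of $K(\overline{\OO'})$
of rank $\ell^{\dim\g-\dim\OO'}\rk\cF$ along $\OO'$.

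To see this we may take $\cF$ graded. Apply to a graded free resolution of $\cF$
over $S(\g)$ the Adams operation with supports of \cite{GS}. It is built
functorially from exterior powers, so it applies to equivariant complexes. It
preserves the support and multiplies the generic length by $\ell$ to the power of
the codimension. The graded character of $\cF$ is the Euler characteristic of the
generators of the resolution, divided by $\prod_\beta(1-te^\beta)$. The operation
applies $\psi^\ell$ to the numerator only, which produces the factor $\vartheta$ at
$t=1$. This proves the claim.

Multiplied by $\vartheta$, \eqref{chars} becomes an equality in
$K(\overline\OO\cup\overline{\OO'})$. Its left side is supported on
$\overline\OO$ and its right side on $\overline{\OO'}$. Their generic ranks are
\[
\dim\St\cdot\ell^{\dim\g}\mult_\OO B
\qquad\text{and}\qquad
\dim\St\cdot\ell^{\dim\g-\dim\OO'}\dim\cA_g .
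\]
Both are positive. So $\OO=\OO'$ and $\dim\cA_g=\ell^{\dim\OO}\mult_\OO B$.

Finally, $\cA_g$ is the product of $[Z:H]$ conjugates of $\End(L)$, and $L=F(V)$.
These factors have the same dimension, because the connected group $G$ fixes the
isomorphism class of each irreducible $u$ module.
\end{proof}

\begin{proof}[Proof of part \textup{(3)}]
Let $C$ be a conjugacy class. By Proposition \ref{regular} there is an irreducible
Verma module $V_0$ with $C\subset\overline{C(V_0)}$. Let $I\subset\CC[G]$ be a
finite dimensional invariant subspace which generates the ideal of
$\overline C$. Form the Koszul complex
\[
K_\bullet=\big(\textstyle\bigwedge^\bullet I\otimes\St\big)\fu V_0 .
\]
Its terms are tilting modules, and its homology is annihilated by $I$.

Suppose that no composition factor of the homology has class $C$. Then the
homology is annihilated by a finite dimensional invariant subspace
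$I'\subset\CC[G]$ which does not vanish on $C$. So for large $n$ the action
$I'^{\otimes n}\fu K_\bullet\to K_\bullet$ is zero in the derived category. There
are no higher extensions between tilting modules, so this map is null homotopic.
Applying $[V_0,-]$, we find that $I'^n$ annihilates
$[V_0,V_0]/I[V_0,V_0]$. But $[V_0,V_0]$ is finitely generated and faithful over
$\CC[\overline{C(V_0)}]$, so this quotient has support $\overline C$. The
contradiction proves the first assertion.

Now let $N$ be an irreducible $U_\zeta$ module with $\ell$-character $\chi$.
Choose an irreducible highest weight module $V$ with $g(\chi)\in C(V)$. The module
$F(P\fu V)=\Pi$ is a generator of $\Umod$. So $N$ is a composition factor of
$F(W)$ for some composition factor $W$ of $P\fu V$. By Theorem \ref{main} it is a
direct summand.
\end{proof}

\begin{remark}\label{alcove}
The hypothesis of part (2) holds whenever $M$ has infinitesimal character $\rho$.
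Indeed, $\ell$ exceeds the Coxeter number, so $\Delta(-\rho)$ is antidominant. By
linkage, $\Ind(L)$ is then irreducible for every irreducible highest weight
module $L$ with this infinitesimal character. So the matrices $c_n$ are invertible
on the Verma module of highest weight $0$. By the Bernstein--Gelfand equivalence
they are invertible over the corresponding central quotient of $U(\g)$. Hence
$\Ind(M)=\Coind(M)=\Irr(M)$.
\end{remark}

\end{document}
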